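\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\note}[1]{\smallskip\noindent\textit{#1.}\hspace{2mm}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\CW}{\mathcal W}
\newcommand{\CE}{\mathcal E}

\begin{document}
\title[A Wiener criterion for large solutions]{A Wiener criterion for large solutions of semilinear elliptic equations with general absorption and forcing term}
\author{Claude}
\date{Autonomous unpublished manuscript}

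\begin{abstract}
We consider $-\Delta u+g(u)=f$ in a domain of $\R^N$ with compact boundary. Here $f\ge0$ is locally integrable and $g$ is a nondecreasing function of Keller--Osserman type. We give a Wiener test which is necessary and sufficient for the maximal solution to blow up at a given boundary point. No convexity or doubling condition is imposed on $g$. When $f=0$, and for a class of $g$ containing all powers and exponentials, the test reduces to one with an Orlicz capacity. We also prove that the classical Wiener criterion is necessary for blow-up to occur for every $g$, which answers a question of Marcus and V\'eron.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge2$, be a domain with non-empty compact boundary and put $F=\R^N\setminus\Omega$. This paper is concerned with the equation
\begin{equation}\label{eqf}
-\Delta u+g(u)=f\quad\text{in }\Omega,
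\end{equation}
where $f\in L^1_{loc}(\Omega)$ is nonnegative. We extend $f$ by zero on $F$. The function $g$ will always satisfy
\begin{equation}\label{basic}
g\in C(\R),\qquad g\text{ nondecreasing},\qquad g(0)\ge0,
\end{equation}
and the condition of Keller \cite{Ke} and Osserman \cite{Os},
\begin{equation}\label{KO}
\int_a^\infty\Big(\int_0^tg(s)\,ds\Big)^{-1/2}dt<\infty\qquad\forall a>0 .
\end{equation}
Solutions are taken in the sense of distributions, with $u$ and $g(u)$ locally integrable. We assume that the equation with $f=0$ has a subsolution; this is automatic if $\Omega$ is bounded or $g$ has a zero. Then \eqref{eqf} has a maximal solution $\bar u_f$, by \cite[Theorem 1.1]{MV}. A solution \emph{blows up} at $y\in\partial\Omega$ if its essential limit at $y$ is $+\infty$, and it is \emph{large} if it blows up at every boundary point.

Marcus and V\'eron \cite{MV} proved that $\bar u_f$ is large whenever $\Omega$ satisfies the classical Wiener criterion. They asked whether this criterion is necessary if all $g$ are allowed (Open problem 1 in \cite{MV}). For an individual $g$ it need not be. When $f=0$ and $g(u)=|u|^{q-1}u$, the exact condition is a Wiener test with the capacity $C_{2,q'}$. This is due to Dhersin and Le Gall \cite{DL} for $q=2$ and to Labutin \cite{La} for $q>1$; pointwise versions are in \cite{MV2}. For $g(u)=e^u-1$, Nguyen and V\'eron \cite{NV} obtained a sufficient condition in terms of the $(N-2)$-dimensional Hausdorff content. Orlicz capacities have been used for removable sets and measure data by Kuznetsov \cite{Ku}, by Marcus \cite{Ma} (for convex $g$ which is doubling together with its conjugate) and by V\'eron \cite{Ve} (for the exponential). As far as we know, a necessary and sufficient condition for the existence of large solutions has been available only for powers.

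We give such a condition for all $g$ and $f$ as above. Only large values of $u$ matter, so we put
$$\gamma(t)=(g(t)-g(1))_+ .$$
If $B$ is a ball and $\varphi\in L^\infty_+(B)$, let $u=u[\varphi,B]\in C^1(\bar B)$ solve
$$-\Delta u+\gamma(u)=\varphi\quad\text{in }B,\qquad u=0\quad\text{on }\partial B .$$
The part of the mass of $\varphi$ which escapes absorption is the \emph{flux}
$$\Phi(\varphi,B)=\int_B(\varphi-\gamma(u))\,dx=-\int_{\partial B}\partial_{\mathbf n}u\,dS .$$

\begin{definition}\label{defcap}
Let $K\subset B$ be compact. Let $f\ge0$ have compact support in $B$ and be locally integrable in $B\setminus K$. We put
$$C_g(K,f;B)=\inf_O\ \sup\{\Phi(\varphi,B):\ \varphi\in L^\infty_+(B),\ \varphi\le f\text{ a.e. in }B\setminus O\},$$
where $O$ runs over the open sets with $K\subset O\Subset B$. When $f=0$ we write $C_g(K,B)$.
\end{definition}

Thus $C_g(K,B)$ is the largest flux that can be produced by sources placed arbitrarily close to $K$. Given $y\in\partial\Omega$, write
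$$r_k=4^{-k},\qquad B^k=B_{r_k}(y),\qquad F_k=F\cap\overline{B^k},\qquad f_k=f\chi_{B^k},$$
and
$$\CW_g(f,y)=\sum_{k=1}^\infty r_k^{2-N}\,C_g(F_k,f_k;B^{k-1}).$$
Our main result is the following.

\begin{theorem}\label{main}
The maximal solution $\bar u_f$ blows up at $y\in\partial\Omega$ if and only if $\CW_g(f,y)=\infty$. Hence \eqref{eqf} has a large solution if and only if $\CW_g(f,y)=\infty$ for every $y\in\partial\Omega$.
\end{theorem}

\begin{corollary}\label{cor}
If $\CW_g(0,y)=\infty$, then $\bar u_f$ blows up at $y$ for every $f$. If $\CW_g(0,y)<\infty$ and the Newtonian potential of $f_1$ (logarithmic if $N=2$) is finite at $y$, then no solution of \eqref{eqf} blows up at $y$.
\end{corollary}

\note{Remark} The difficult part of Theorem \ref{main} is the necessity. For convex $g$ with $g(0)=0$, sums of positive supersolutions are supersolutions, and the contributions of different scales can be added. For general $g$, a sum of $\Lambda$ such functions is a supersolution only for $\Lambda g$, and this factor cannot be removed by rescaling $u$. We remove it in Proposition \ref{key}. It says that weakening the absorption by a fixed factor multiplies a small flux by at most a constant, which does not depend on $g$.

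\smallskip
The next result describes the capacity without reference to the equation. Put
$$\gamma^*(s)=\sup_{t\ge0}(st-\gamma(t)),\qquad g^*(s)=\sup_{t\ge0}(st-g(t)+g(0)).$$
With $G_B$ the Green operator of $B$, define the Orlicz capacity
$$\Capa_{g^*}(K,B)=\inf\Big\{\int_Bg^*(\varphi)\,dx:\ \varphi\in L^\infty_+(B),\ G_B\varphi\ge1\text{ on }K\Big\}.$$

\begin{theorem}\label{explicit}
{\rm(i)} If $g$ is convex, then
$$C_g(K,f;B)=\inf_\zeta\int_B\Big(\zeta\,\gamma^*\Big(\frac{\Delta\zeta}{\zeta}\Big)+f\zeta\Big)dx,$$
where $0\le\zeta\in C^2(\bar B)$, $\zeta=0$ near $K$ and $\zeta=1$ on $\partial B$.

{\rm(ii)} Let $g$, convex or not, satisfy
\begin{equation}\label{nabla}
g(\ell t)\ge2\ell\,g(t)\quad\text{for some }\ell>1\text{ and all large }t .
\end{equation}
Then $\CW_g(0,y)=\infty$ if and only if
\begin{equation}\label{orlicz}
\sum_{k=1}^\infty r_k^{2-N}\Capa_{g^*}(F_k,B^{k-1})=\infty .
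\end{equation}
\end{theorem}

\note{Remark} (a) Condition \eqref{nabla} puts no upper bound on the growth of $g$. For powers, \eqref{orlicz} is Labutin's test with the capacity taken relative to $B^{k-1}$. For $g(t)=e^{t^\alpha}-1$ ($t\ge0$, $\alpha>0$), one may replace $g^*(s)$ in \eqref{orlicz} by $s\log^{1/\alpha}(1+s)$. In particular the existence of large solutions of $\Delta u=e^u-1$ is decided by the $L\log L$ capacity. The condition of \cite{NV} is not necessary; see Example \ref{ex1}.

(b) Without \eqref{nabla}, assertion (ii) is false even for convex $g$; see Example \ref{ex2}. If $g$ is not convex and fails \eqref{nabla}, we have no formula for $C_g$ other than Definition \ref{defcap}.

\smallskip
Our last theorem answers the question of \cite{MV} in the affirmative. We denote by $\capa(K,B)$ the electrostatic capacity of $K$ relative to $B$.

\begin{theorem}\label{classical}
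Let $y\in\partial\Omega$. If the classical Wiener criterion
\begin{equation}\label{wiener}
\sum_{k=1}^\infty r_k^{2-N}\capa(F_k,B^{k-1})=\infty
\end{equation}
holds, then $\CW_g(0,y)=\infty$ for every $g$. If it fails, there is a convex $g$ satisfying \eqref{basic}, \eqref{KO} and $g(0)=0$ for which $\bar u_0$ does not blow up at $y$.
\end{theorem}

\note{Remark} The first assertion, with Corollary \ref{cor}, gives back the existence of large solutions proved in \cite{MV}. The second is analogous to a theorem of Brezis, Marcus and Ponce \cite{BMP}, by which a positive measure is an admissible datum for every $g$ only if it vanishes on sets of zero electrostatic capacity.

\section{Estimates of the flux}

Differential inequalities are understood in the sense of distributions. We use freely two consequences of Kato's inequality: the comparison principle, and the fact that the minimum of two supersolutions is a supersolution. By \cite{Ke,Os}, for every $\theta>0$ and every ball there is a solution $\Psi\ge1$ of $\Delta\Psi=\theta\gamma(\Psi)$ which blows up on the boundary of the ball. Consequently, if $\varphi$ vanishes outside a fixed $O\Subset B$, then $u[\varphi,B]$ is bounded near $\partial B$ independently of $\varphi$. In particular $C_g(K,f;B)$ is finite. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$. The area of the unit sphere is $\sigma_N$.

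\begin{lemma}\label{flux}
Let $B=B_R(z)$, $\varphi\in L^\infty_+(B)$, $u=u[\varphi,B]$ and $\Phi=\Phi(\varphi,B)$.

{\rm(i)} We have $\min(u,1)=G_B\nu$, where $\nu$ is a positive measure of mass $\Phi$ which equals $\varphi\,dx$ on $\{u<1\}$. Moreover $|\{u>1\}|\le CR^2\Phi$.

{\rm(ii)} If $u\ge m\ge0$ on a compact set $K\subset B$, then $\Phi\ge\min(m,1)\capa(K,B)$.

{\rm(iii)} Suppose that $\varphi=0$ outside $B_\rho(z)$, with $3\rho<R$, and let $m$ be the minimum of $u$ on $\bar B_\rho(z)$. Then $u\le m$ in $B\setminus B_{3\rho}(z)$, and $\Phi\le m\capa(\bar B_{3\rho}(z),B)$.
\end{lemma}

\begin{proof}
Since $\gamma=0$ on $(-\infty,1]$, the supersolution $\min(u,1)$ is superharmonic. It coincides with $u$ near $\partial B$. This gives (i), because $|\{u>1\}|\le\int G_B\nu\le CR^2\nu(B)$. In (ii), $\min(u,1)$ dominates $\min(m,1)$ times the capacitary potential of $K$, and we compare normal derivatives on $\partial B$.

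For (iii) we use Alexandrov's reflection. Let $x\in B\setminus B_{3\rho}(z)$ and $x'\in\bar B_\rho(z)$. The half-space $H=\{w:|w-x|<|w-x'|\}$ does not meet $\bar B_\rho(z)$. Hence the reflection $\pi$ in $\partial H$ maps $H\cap B$ into $B$. In $H\cap B$, $u$ solves $\Delta u=\gamma(u)$ and $u\circ\pi$ is a supersolution, and $u\le u\circ\pi$ on the boundary. Thus $u(x)\le u(x')$. Finally $u$ is subharmonic in $B\setminus\bar B_{3\rho}(z)$, so it is dominated there by $m$ times the capacitary potential of $\bar B_{3\rho}(z)$.
\end{proof}

We also note that
\begin{equation}\label{chain}
\capa(K,B)\le C_g(K,B)\le C_g(K,f;B)\le C_g(K,B)+\int_Bf\,dx .
\end{equation}
Indeed, if $\xi\in C_c^\infty(O)$, $0\le\xi\le1$ and $\xi=1$ on $K$, then $u[M\chi_O,B]\ge\xi$ for large $M$. So the first inequality follows from Lemma \ref{flux}(ii). The last one holds because $u[\varphi,B]\ge u[\varphi\chi_O,B]$, whence $\Phi(\varphi,B)\le\Phi(\varphi\chi_O,B)+\int_{B\setminus O}\varphi$.

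\section{Weakening the absorption}

\begin{proposition}\label{key}
For every $\theta\in(0,1)$ there exist $\eta_0>0$ and $A\ge1$, depending only on $N$ and $\theta$, with the following property. Let $D=B_{4\rho}(z)$, let $\varphi\in L^\infty_+(D)$ vanish outside $B_\rho(z)$, and suppose that $\Phi(\varphi,D)\le\eta_0\rho^{N-2}$. Then $u=u[\varphi,D]$ satisfies $u<1$ outside $B_{3\rho}(z)$, and there exists $v\in C(\bar D)$ such that
$$v\ge u,\qquad v=Au\ \text{ near }\partial D,\qquad-\Delta v+\theta\gamma(v)\ge\varphi\ \text{ in }D .$$
\end{proposition}

The idea is to spread the absorption occurring on each set $\{u>s\}$ over a set about $1/\eps$ times larger. To keep the function above $s$ on the larger set, it suffices to multiply it by $C\eps^{-1+1/N}$. The net gain is $\eps^{1/N}$. The second point is proved by a localized form of Talenti's argument \cite{Ta} on level sets.

\begin{proof}
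Let $\eps>0$ be small, to be fixed at the end. By Lemma \ref{flux}, we can choose $\eta_0$ so that $u<1$ outside $B_{3\rho}(z)$ and $|\{u>1\}|\le\eps(\rho/4)^N$.

\note{Step 1: Construction} Fix a smooth, radially nonincreasing function $\psi$ with $\psi=1$ in $B_{1/2}$ and $\psi=0$ outside $B_1$. For $s\ge1$ put $E_s=\{u>s\}$ and let $\hat E_s$ be the set of $x\in\R^N$ such that
\begin{equation}\label{dens}
r^{-N}\int_{E_s}\psi\Big(\frac{w-x}r\Big)dw>\eps
\end{equation}
for some $r>0$. The sets $\hat E_s$ are open and decrease with $s$. They contain $E_s$ if $\eps<\int\psi$. In \eqref{dens} we necessarily have $r<\rho/4$, and $B_r(x)$ meets $B_{3\rho}(z)$. Hence
\begin{equation}\label{inside}
x\in B_{13\rho/4}(z),\qquad B_{2r}(x)\Subset D .
\end{equation}
Let $d_s(x)=\dist(x,\R^N\setminus\hat E_s)$. Testing \eqref{dens} at a nearest point of $\R^N\setminus\hat E_s$, with $r=4a$, we find
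\begin{equation}\label{sparse}
d_s(x)\le a\ \Longrightarrow\ |E_s\cap B_a(x)|\le(4a)^N\eps .
\end{equation}

For $a>0$ define
$$k_a(x)=\frac1{\sigma_N}\int_{|x|}^a\Big(1-\frac{\tau^N}{a^N}\Big)\tau^{1-N}d\tau\quad\text{if }|x|<a,$$
and $k_a(x)=0$ otherwise. Then $k_a\ge0$ and $-\Delta k_a=\delta_0-\chi_{B_a}/|B_a|$. Put
$$p_s(x)=\int_{E_s}k_{d_s(w)/2}(x-w)\,dw .$$
This function is continuous and vanishes outside $\hat E_s$. If $|x-w|<d_s(w)/2$, then $|x-w|<d_s(x)$ and $d_s(w)/2>d_s(x)/3$. Therefore \eqref{sparse}, with $a=d_s(x)$, gives
\begin{equation}\label{ps}
\Delta p_s\le-\chi_{E_s}+C\eps\chi_{\hat E_s}.
\end{equation}
In $\hat E_s$ we have $\Delta d_s\le(N-1)/d_s$. So $\Delta(d_s-\tau)_+^2\le2N\chi_{\hat E_s}$ in $\R^N$ for every $\tau>0$, and in the limit $\Delta d_s^2\le2N\chi_{\hat E_s}$.

Now define
$$W=u+\int_1^\infty(p_s+\eps d_s^2)\,d\gamma(s),\qquad u^\sharp(x)=\sup\{s\ge1:x\in\hat E_s\},$$
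with $u^\sharp=1$ outside $\hat E_1$. The integrand vanishes for $s\ge\max u$. Thus $W$ is continuous, $W\ge u$, and $W=u$ outside $B_{13\rho/4}(z)$. Since $\int_1^\infty\chi_{E_s}d\gamma(s)=\gamma(u)$, and likewise for $\hat E_s$ and $u^\sharp$,
\begin{equation}\label{Weq}
-\Delta W\ge\varphi-C\eps\gamma(u^\sharp)\quad\text{in }D .
\end{equation}

We shall prove that, if $\eps$ is small enough,
\begin{equation}\label{claim}
x\in\hat E_t\ \Longrightarrow\ W(x)\ge c_1\eps^{1-1/N}t,
\end{equation}
with $c_1=c_1(N)\le1$. Granting this, put $A=c_1^{-1}\eps^{-1+1/N}$ and $v=AW$. Then $v\ge u^\sharp$ in $\hat E_1$, and \eqref{Weq} yields $-\Delta v\ge\varphi-C\eps^{1/N}\gamma(v)$. It remains only to take $C\eps^{1/N}\le\theta$.

\note{Step 2: Proof of \eqref{claim}, low levels} Let $r$ be a radius for which \eqref{dens} holds with $s=t$. The construction commutes with translations, and with dilations provided that $\gamma$ is multiplied by the square of the ratio. So we may assume $x=0$ and $r=1$. By \eqref{inside}, $\Delta u\le\gamma(u)$ in $B_2$. Put
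$$\omega=W(0),\qquad m(s)=\int_{E_s}\psi,\qquad s_0=\sup\{s\in[1,t]:d_s(0)\ge5\},$$
with $s_0=1$ if this set is empty. Note that $m(t)>\eps$.

Let $1\le s<s_0$. Then $d_s(0)\ge5$ and $d_s\ge4$ in $B_1$, so $p_s(0)\ge c|E_s\cap B_1|\ge c\,m(s)$. By the definition of $W$,
\begin{equation}\label{low}
\eps\gamma(s_0)+\int_1^{s_0}m(s)\,d\gamma(s)\le C\omega .
\end{equation}
The function $W_0=\min(u,s_0)+\int_1^{s_0}p_s\,d\gamma(s)$ is nonnegative and $W_0(0)\le\omega$. By \eqref{ps} and \eqref{low}, $\Delta W_0\le C\eps\gamma(s_0)\le C\omega$ in $B_2$. Every nonnegative superharmonic function $h$ in $B_2$ satisfies the weak Harnack inequality $\|h\|_{L^{N/(N-1)}(B_1)}\le Ch(0)$. Applying it to $W_0+C\omega(4-|x|^2)$, we get
\begin{equation}\label{harnack}
\|\min(u,s_0)\|_{L^{N/(N-1)}(B_1)}\le C\omega .
\end{equation}
If $s_0\ge t/2$, then \eqref{claim} follows, because $|E_t\cap B_1|>\eps$.

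\note{Step 3: Proof of \eqref{claim}, high levels} Assume that $s_0<t/2$. For $s_0<s\le t$ we have $d_s(0)<5$, so by \eqref{sparse}
\begin{equation}\label{high}
m(s)\le|E_s\cap B_1|\le C\eps .
\end{equation}
Together with \eqref{harnack} this gives
\begin{equation}\label{mean}
\int_{B_1}\min(u,t)\le C(\omega+\eps t).
\end{equation}

For such $s$, let $d=d_s(0)$ and choose $x'\notin\hat E_s$ with $|x'|=d$. Since $\psi((w-x')/(1+2d))\ge\psi(w)$ for all $w$, we have $m(s)\le(1+2d)^N\eps$. Hence $\delta(s):=m(s)-m(t)\le C\eps\,d_s(0)$, and therefore
\begin{equation}\label{square}
\int_{s_0}^t\delta(s)^2d\gamma(s)\le C\eps^2\int_{s_0}^td_s(0)^2d\gamma(s)\le C\eps\omega .
\end{equation}

Let $s_0<a<b<t$. Let $\Theta$ be the continuous function which equals $1$ on $[0,a]$, is linear on $[a,b]$, and vanishes on $[b,\infty)$. Its primitive $\Theta_1(\tau)=\int_0^\tau\Theta$ satisfies $0\le\Theta_1(\tau)\le\min(\tau,t)$. Testing $\Delta u\le\gamma(u)$ with $\psi\Theta(u)$, we obtain
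$$\frac1{b-a}\int_{\{a<u<b\}}\psi|\nabla u|^2\le\int_{\{u\le b\}}\psi\gamma(u)-\int\Theta_1(u)\Delta\psi .$$
The first term on the right equals $\int_1^b(m(s)-m(b))\,d\gamma(s)$. So, by \eqref{low} and \eqref{mean},
\begin{equation}\label{energy}
\frac1{b-a}\int_{\{a<u<b\}}\psi|\nabla u|^2\le X(b):=C(\omega+\eps t)+\int_{s_0}^b\delta(s)\,d\gamma(s).
\end{equation}

Next put $T=(\min(u,b)-a)_+$. By the inequalities of H\"older and Sobolev and by \eqref{high},
\begin{align*}
(b-a)\eps\le\int_{E_t}\psi T&\le C\eps^{1/N}\|\psi T\|_{L^{N/(N-1)}}\\
&\le C\eps^{1/N}\Big(\int_{\{a<u<b\}}\psi|\nabla u|+(b-a)\eps\Big).
\end{align*}
For small $\eps$ it follows that $\int_{\{a<u<b\}}\psi|\nabla u|\ge c(b-a)\eps^{1-1/N}$. By the Cauchy--Schwarz inequality and \eqref{energy},
$$c\,\eps^{2-2/N}(b-a)\le(m(a)-m(b))\,X(b).$$
Thus $c\,\eps^{2-2/N}\le-m'(b)X(b)$ for a.e. $b\in(s_0,t)$.

We integrate this over $(s_0,t)$. Since $m$ is monotone, $\int_s^t(-m')\le\delta(s)\le C\eps$ for $s>s_0$. By Fubini's theorem and \eqref{square},
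$$c\,\eps^{2-2/N}t\le C\eps(\omega+\eps t)+\int_{s_0}^t\delta(s)^2d\gamma(s)\le C\eps\omega+C\eps^2t .$$
For small $\eps$ the last term is absorbed, and $\omega\ge c\,\eps^{1-2/N}t$. This implies \eqref{claim}.
\end{proof}

\section{Existence and non-existence of large solutions}

Throughout this section $y=0$ and $c_k=r_k^{2-N}C_g(F_k,f_k;B^{k-1})$.

We recall the construction of $\bar u_f$ in \cite[Section 2]{MV}. Let $\Omega_n\Subset\Omega$ be a smooth exhaustion. Let $u_{n,M}$ be the minimal large solution in $\Omega_n$ with forcing term $\min(f,M)$. It is continuous, it increases with $M$, it dominates $\bar u_0$, and
$$\bar u_f=\lim_{n\to\infty}\lim_{M\to\infty}u_{n,M}.$$

\begin{proof}[Proof of Theorem \ref{main}: sufficiency]
Assume that $\sum c_k=\infty$. We follow the classical scheme of iterating infima over shrinking balls.

Choose $R>1$ with $\partial\Omega\subset B_R$, and $a\ge0$ with $\bar u_0\ge-a$ on $\Omega\cap\partial B_R$. By comparison, $u_{n,M}\ge-a-g(0)(R^2-|x|^2)/2N$ in $\Omega_n\cap B_R$. Hence there is a constant $b$, independent of $n$ and $M$, such that $U=u_{n,M}+b-g(1)|x|^2/2N$ satisfies
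$$U\ge\max(u_{n,M},0),\qquad-\Delta U+\gamma(U)\ge\min(f,M)\quad\text{in }\Omega_n\cap B_1 .$$
We put $U=\infty$ outside $\Omega_n$.

Fix $t>0$. Choose $l$ with $\gamma(t)\sum_{k\ge l}r_{k-1}^2\le1$, and let $p>l$. Given $n$, and $l\le k\le p$, take an open set $O$ with $F_k\subset O\subset B_{5r_k/4}\setminus\bar\Omega_n$. Then take $\varphi_k\in L^\infty_+$ such that $\varphi_k\le f_k$ outside $O$ and $\Phi(\varphi_k,B^{k-1})\ge\frac12c_kr_k^{N-2}$. For large $M$, all the $\varphi_k$ are at most $\min(f,M)$ in $\Omega_n$, so that $V_k:=u[\varphi_k,B^{k-1}]\le U$. By Lemma \ref{flux}(iii) with $\rho=5r_k/4$, we have $V_k\ge c\,c_k$ in $B^k$.

Let $\lambda_k=\inf_{B^k}U$, and suppose that $\lambda_p\le t/2$. Then $\lambda_k\le t/2$ for all $k\le p$. In the open set $B^{k-1}\cap\{U<t\}$ the function
$$Z=U-\lambda_{k-1}+\gamma(t)(r_{k-1}^2-|x|^2)/2N$$
satisfies $-\Delta Z\ge\min(f,M)\ge-\Delta V_k/2$. At a boundary point of this set, either $V_k=0\le Z$, or $U=t$ and $Z\ge t/2\ge V_k/2$. Hence $Z\ge V_k/2$ in the set, and
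$$\lambda_k\ge\lambda_{k-1}+c\,c_k-\gamma(t)r_{k-1}^2 .$$
Summing, we get $t/2\ge c\sum_{k=l}^pc_k-1$. This is false for some $p$ which is independent of $n$ and $M$. For that $p$ we have $\lambda_p>t/2$, and in the limit $\bar u_f\ge t/2-b$ a.e. in $\Omega\cap B^p$. As $t$ is arbitrary, $\bar u_f$ blows up at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: necessity]
Assume that $\sum c_k<\infty$ and that a solution $u$ of \eqref{eqf} blows up at $0$. We shall reach a contradiction.

\note{Step 1: Choice of parameters} Take a locally finite covering of $\R^N\setminus\{0\}$ by balls $B_{\rho_j}(z_j)$, $j\ge1$, with $\rho_j=|z_j|/8$, such that no point lies in more than $\Lambda=\Lambda(N)$ of the balls $D_j=B_{4\rho_j}(z_j)$. Let $\eta_0$ and $A$ be given by Proposition \ref{key} with $\theta=1/(\Lambda+2)$.

Let $\eta=\eta(N)>0$ be small and put $c_k'=c_k+2^{-k}\eta$. Choose $l\ge2$ with $\sum_{k\ge l}c_k'\le2\eta$. Denote by $G$ the Green operator, and also the Green function, of $B^{l-1}$. Let $\Psi\ge1$ solve $\Delta\Psi=\theta\gamma(\Psi)$ in $B^{l+1}$ and blow up on $\partial B^{l+1}$. Put
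$$t=\Psi(0)+A+4 .$$
Choose $r\le r_{l+2}$ such that $\gamma(t)r^2\le1$ and $u\ge t$ a.e. in $\Omega\cap B_r$. Then choose $n$ such that
\begin{equation}\label{choicen}
r_{n-1}\le r/4,\qquad Ac_n'\sup\{G(x,w):|x|\ge r/2,\ |w|\le r/4\}\le1 .
\end{equation}

For $l\le k\le n$, let $O_k\supset F_k$ be almost optimal in Definition \ref{defcap}. The set $O=\bigcap_{k=l}^n\big(O_k\cup(\R^N\setminus\overline{B^k})\big)$ is open and contains $F$. For every bounded $\varphi\ge0$ such that $\varphi\le f$ outside $O$, we then have
\begin{equation}\label{small}
\Phi(\varphi\chi_{B^k},B^{k-1})\le c_k'r_k^{N-2},\qquad l\le k\le n .
\end{equation}

\note{Step 2: Extension of $u$ across $F$} Let $\xi$ be smooth, with $0\le\xi\le1$, $\xi=0$ near $F$ and $\xi=1$ near $\R^N\setminus O$. Put $\tilde u=t+\xi(u_+-t)$. Then $\tilde u\ge t$ a.e. in $B_r$. We have $u\in W^{1,1}_{loc}(\Omega)$ and, by Kato's inequality, $-\Delta u_++\gamma(u_+)\le f$ in $\Omega$. Hence $-\Delta\tilde u+\gamma(\tilde u)\le h$ in $B^l$, where
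$$h=\xi f+2|\nabla\xi||\nabla u|+|u_+-t||\Delta\xi|+(\gamma(\tilde u)-\xi\gamma(u_+))_+\in L^1(B^l).$$
Note that $h=f$ outside $O$ and $h=\gamma(t)$ near $F$.

For large $M$, the potential $P=G[(h-M)_+\chi_{B^l}]$ is therefore harmonic near $0$, and $P(0)\le1$. Fix such an $M$ and put $\varphi=\min(h,M)\chi_{B^{l+1}}$. This function satisfies \eqref{small}. Since $\Delta(\tilde u-P)\ge-M$ in $B^l$, the function $\tilde u-P$ is bounded above in $B^{l+1}$. Moreover
\begin{equation}\label{sub}
-\Delta(\tilde u-P)+\gamma(\tilde u-P)\le\varphi\quad\text{in }B^{l+1}.
\end{equation}

\note{Step 3: Local solutions} Split $B^{l+1}\setminus B^n$ into finitely many disjoint non-empty Borel sets $Q_j\subset B_{\rho_j}(z_j)$, $j\in J$. Put also $z_0=0$, $\rho_0=r_n$, $Q_0=B^n$ and $D_0=B^{n-1}$. For $j\in J\cup\{0\}$ let
$$\varphi_j=\varphi\chi_{Q_j},\qquad V_j=u[\varphi_j,D_j],\qquad\min(V_j,1)=G_{D_j}\nu_j .$$
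For $l\le k\le n$ let
$$J_k=\{j\in J:D_j\cap B^{k+1}\ne\emptyset\},\qquad V^k=u[\varphi\chi_{B^k},B^{k-1}].$$
Then $J_l=J$ and $J_n=\emptyset$. If $j\in J_k$, then $D_j\subset B^k$, and consequently $V_j\le V^k$ in $D_j$.

Given $j\in J$, let $k$ be the largest index such that $j\in J_k$. Then $\rho_j$ is comparable to $r_k$. Let $m_j$ be the minimum of $V_j$ on $\bar B_{\rho_j}(z_j)$. Lemma \ref{flux}(ii), applied to $V^k$, and \eqref{small} give $\min(m_j,1)\le C\eta$. If $\eta$ is small, Lemma \ref{flux}(iii) now yields
$$\Phi(\varphi_j,D_j)\le C\eta\rho_j^{N-2}\le\eta_0\rho_j^{N-2}.$$
By \eqref{small}, the same holds for $j=0$. So Proposition \ref{key} applies to each $V_j$ and provides a function $v_j$. It also shows that $\nu_j$ is supported in $\bar B_{3\rho_j}(z_j)$.

\note{Step 4: The measure $\nu=\sum_{j\in J}\nu_j$ satisfies $G\nu(0)\le1$} Let $j\in J$, $w\in\operatorname{supp}\nu_j$ and $x\notin D_j$. Then $|x-w|\ge|w|/11$ and $|w|\le r_l$, so $G(x,w)\le CG(0,w)$. Thus $G\nu_j\le CG\nu_j(0)$ outside $D_j$. In $D_j$ the function $G\nu_j-\min(V_j,1)$ is harmonic, whence $G\nu_j\le1+CG\nu_j(0)$ there. It follows that
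$$G\nu\le\Lambda':=\Lambda+CG\nu(0)<\infty\quad\text{in }B^{l-1}.$$

Let $\nu^k=\sum_{j\in J_k}\nu_j$ and $P_k=G_{B^{k-1}}\nu^k$, so that $P_k\le\Lambda'$. In the open set $\{V^k<1\}$, Lemma \ref{flux}(i) gives
$$-\Delta P_k=\sum_{j\in J_k}\varphi_j\le\varphi\chi_{B^k}\le-\Lambda'\Delta V^k .$$
On the boundary of this set, and hence inside it, $P_k\le\Lambda'V^k$. Comparing normal derivatives on $\partial B^{k-1}$ and using \eqref{small}, we obtain
$$\nu(B^{k+1})\le\nu^k(\R^N)\le\Lambda'c_k'r_k^{N-2},\qquad l\le k\le n .$$
Since $\nu=\nu^l$ and $\nu(B^{n+1})=0$,
$$G\nu(0)=\frac1{\sigma_N}\int_0^{r_{l-1}}\frac{\nu(B_s)}{s^{N-1}}\,ds\le C\Lambda'\sum_{k=l}^nc_k'\le C\eta\,(1+G\nu(0)).$$
For small $\eta$ this proves the assertion.

\note{Step 5: Conclusion} For $j\in J\cup\{0\}$ define, in $B^{l-1}$,
$$\tilde v_j=\begin{cases}v_j+A(G\nu_j-G_{D_j}\nu_j)&\text{in }D_j,\\ AG\nu_j&\text{outside }D_j.\end{cases}$$
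The two expressions agree near $\partial D_j$, and $\tilde v_j-v_j$ is nonnegative and harmonic in $D_j$. Therefore $\tilde v_j\ge0$ and
$$-\Delta\tilde v_j+\theta\gamma(\tilde v_j)\chi_{D_j}\ge\varphi_j .$$
Put $S=\Psi+\sum_{j\in J}\tilde v_j$. Since $\gamma$ is nondecreasing and $\theta(\Lambda+2)=1$,
$$-\Delta S+\gamma(S)\ge0,\qquad-\Delta(S+\tilde v_0)+\gamma(S+\tilde v_0)\ge\varphi\quad\text{in }B^{l+1}.$$
As $S$ blows up on $\partial B^{l+1}$, \eqref{sub} implies that $\tilde u-P\le S+\tilde v_0$. By \eqref{choicen}, $\tilde v_0\le1$ for $|x|\ge r/2$. Hence $S+P\ge t-1$ a.e. in $B_r\setminus B_{r/2}$.

The function $\min(S+P,t)+\gamma(t)(r^2-|x|^2)/2N$ is superharmonic in $B_r$ and continuous near $0$. So its value at $0$ is at least $t-1$. On the other hand $0\notin D_j$ for $j\in J$, and Step 4 gives $S(0)\le\Psi(0)+A$. The same value is therefore at most $\Psi(0)+A+2=t-2$, a contradiction.

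The second assertion of the theorem follows from the first, since $\bar u_f$ dominates every solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The condition on the potential means that $\sum r_k^{2-N}\int f_k<\infty$. Both assertions follow from \eqref{chain} and Theorem \ref{main}.
\end{proof}

\section{Explicit forms of the capacity}

For $\zeta\ge0$ put
$$\CE(\zeta)=\int_B\sup_{t\ge0}\big(t\Delta\zeta-\gamma(t)\zeta\big)\,dx=\int_B\zeta\,\gamma^*(\Delta\zeta/\zeta)\,dx ;$$
the first expression gives the meaning of the second where $\zeta=0$. The integrand is a nonnegative, convex, lower semicontinuous function of $(\zeta,\Delta\zeta)$. If $\zeta\in W^{2,p}(B)$, $p>N$, and $\zeta=1$ on $\partial B$, Green's formula gives, for $u=u[\varphi,B]$,
\begin{equation}\label{green}
\Phi(\varphi,B)=\int_B\big(u\Delta\zeta-\gamma(u)\zeta+\varphi\zeta\big)\,dx .
\end{equation}
If in addition $\zeta\ge0$ and $\zeta=0$ near $K$, it follows that, for every $g$,
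\begin{equation}\label{upper}
C_g(K,f;B)\le\CE(\zeta)+\int_Bf\zeta\,dx .
\end{equation}

\begin{proof}[Proof of Theorem \ref{explicit}(i)]
One inequality is \eqref{upper}. For the other, fix $O$ and let $C_O$ be the supremum in Definition \ref{defcap}. Put $\varphi_M=M$ in $O$, $\varphi_M=\min(f,M)$ elsewhere, and $u_M=u[\varphi_M,B]$. Let $\zeta_M$ solve
$$\Delta\zeta_M=\gamma'(u_M)\zeta_M\quad\text{in }B,\qquad\zeta_M=1\quad\text{on }\partial B,$$
where $\gamma'$ is the right derivative. By convexity, $t\gamma'(t)-\gamma(t)=\gamma^*(\gamma'(t))$. So \eqref{green} becomes
$$\CE(\zeta_M)+\int_B\varphi_M\zeta_M=\Phi(\varphi_M,B)\le C_O .$$
The functions $\zeta_M$ are subharmonic, with values in $[0,1]$. They are harmonic in a fixed neighborhood of $\partial B$, because $u_M<1$ in such a neighborhood. Along a subsequence they converge in $L^1$ and a.e. to a function $\zeta$, which vanishes in $O$.

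Convolution with a radial mollifier of small radius $\delta$ does not change harmonic functions. It therefore defines functions $\zeta_M^\delta,\zeta^\delta\in C^2(\bar B)$ which coincide with $\zeta_M,\zeta$ near $\partial B$. We have $\CE(\zeta_M^\delta)\le\CE(\zeta_M)$ by Jensen's inequality, and $\zeta_M^\delta\to\zeta^\delta$ in $C^2(\bar B)$. By Fatou's lemma, $\CE(\zeta^\delta)+\int f\zeta\le C_O$. For small $\delta$ the functions $\zeta^\delta$ vanish in a fixed neighborhood of $K$, so $\int f\zeta^\delta\to\int f\zeta$ as $\delta\to0$. Hence the infimum in the theorem does not exceed $C_O$.
\end{proof}

For part (ii) we adapt the method of Baras and Pierre \cite{BP}. In the case of powers it relies on the smooth truncation inequality of Maz'ya and Adams--Polking (see \cite[Section 3.3]{AH}). We need a version that remains valid close to $L^1$.

\begin{lemma}\label{trunc}
Let $B=B_{4r}$, $\varphi\in L^\infty_+(B)$ and $w=G_B\varphi$. If $\Theta$ is convex and nondecreasing on $[0,\infty)$ and $\Theta(0)=0$, then
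$$\int_{B_{3r}\cap\{w<1\}}\Theta\big(|\nabla w|^2/C\big)\,dx\le\int_B\Theta(\varphi)\,dx .$$
\end{lemma}

\begin{proof}
Let $E=B_{3r}\cap\{w<1\}$ and $\lambda\ge0$. Put $w_1=G_B\min(\varphi,\lambda)$ and $w_2=w-w_1$. Both functions take values in $[0,1)$ on $E$.

We claim that $|\nabla w_1|^2\le C_1\lambda$ on $E$, with $C_1=C_1(N)\ge1$. If $\lambda r^2\le1$, this follows from $|\nabla w_1|\le C\lambda r$. Otherwise $a=\lambda^{-1/2}<r$. The gradient estimate for nonnegative functions in $B_a(x)$ then gives $|\nabla w_1(x)|\le C(w_1(x)/a+\lambda a)\le C\lambda^{1/2}$.

Testing the equation of $w_2$ with $\min(w_2,1)$, we get $\int_E|\nabla w_2|^2\le\int_B(\varphi-\lambda)_+$. Consequently
$$\int_E\Big(\frac{|\nabla w|^2}{2C_1}-\lambda\Big)_+dx\le\int_B(\varphi-\lambda)_+\,dx .$$
The lemma follows, since $\Theta(s)=\int_{[0,\infty)}(s-\lambda)_+d\mu(\lambda)$ for a positive measure $\mu$.
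\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}(ii)]
Here constants may also depend on $g$. By \eqref{nabla}, there is $t_0>1$ such that $\gamma(t_0)>0$ and $\gamma(\ell t)\ge2\ell\gamma(t)$ for $t\ge t_0$. After replacing $\ell$ by a high power, this inequality holds on $[1,t_0]$ too, and hence for all $t$. Therefore, for some $a>0$ and $C_0\ge1$,
\begin{equation}\label{index}
\gamma(\eps t)\le C_0\eps^{1+a}\gamma(t)\quad(0<\eps\le1),\qquad\gamma^*(\lambda s)\le C\lambda^{b}\gamma^*(s)\quad(\lambda\ge1),
\end{equation}
where $b=1+1/a$. The second inequality follows from the first by conjugation. Also $\gamma^*(s)\ge s$, because $\gamma(1)=0$.

Since $\gamma^*-g^*$ is bounded, replacing $g^*$ by $\gamma^*$ changes the $k$-th term of \eqref{orlicz} by $O(r_k^2)$. So it suffices to prove the following, for $K\subset\bar B_r$, $B=B_{4r}$ and some $c_0>0$:
\begin{gather}
C_g(K,B)\ge c\Capa_{\gamma^*}(K,B),\label{cmp1}\\
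C_g(K,B)\le C\Capa_{\gamma^*}(K,B)\quad\text{if }\Capa_{\gamma^*}(K,B)<c_0r^{N-2}.\label{cmp2}
\end{gather}

\note{Proof of \eqref{cmp1}} Let $0<\kappa<\Capa_{\gamma^*}(K,B)$. In $C(K)$, the convex set $\{G_B\varphi:\varphi\in L^\infty_+,\ \int\gamma^*(\varphi)\le\kappa\}$ does not meet the open convex set $\{w>1\}$. By the Hahn--Banach theorem there is a positive measure $\mu$ on $K$, of mass $\kappa$, such that $\int\varphi\,G_B\mu\le\kappa$ whenever $\int\gamma^*(\varphi)\le\kappa$. Since $\gamma^*$ is convex and $\gamma^*(0)=0$, it follows that
$$\int_B\big(\varphi\,G_B\mu-\gamma^*(\varphi)\big)\,dx\le\kappa\qquad\forall\varphi\in L^\infty_+(B).$$
Put $\tau=G_B\mu/2$. Take $\varphi=\gamma(\tau)/(C_0\tau)$ on $\{0<\tau\le n\}$ and $\varphi=0$ elsewhere. By \eqref{index}, $\varphi s\le\gamma(s)$ for $s\ge\tau$, so $\gamma^*(\varphi)\le\varphi\tau$. Letting $n\to\infty$ we obtain $\int\gamma(\tau)\le C_0\kappa$. By \eqref{index} again, there is $\eps=\eps(g)>0$ such that $\int\gamma(\eps G_B\mu)\le\eps\kappa/2$.

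Given $O\supset K$, let $\mu'$ be a radial mollification of $\mu$ supported in $O$. Then $u[\eps\mu',B]\le\eps G_B\mu'\le\eps G_B\mu$. Hence $\Phi(\eps\mu',B)\ge\eps\kappa/2$, and \eqref{cmp1} follows.

\note{Proof of \eqref{cmp2}} Let $G_B\varphi_0\ge1$ on $K$, with $\int\gamma^*(\varphi_0)<c_0r^{N-2}$. Then $\int\varphi_0<c_0r^{N-2}$. Put $\varphi=4\varphi_0\chi_{B_{2r}}$ and $w=G_B\varphi$. The Green function is at most $Cr^{2-N}$ at distances larger than $r$. So, if $c_0$ is small, $w\ge2$ on $K$ and $w\le1/4$ outside $B_{3r}$.

Fix $q>2b$. Let $H\in C^2(\R)$ be nonincreasing, with $H=1$ on $(-\infty,1/4]$ and $H(s)=(1-s)_+^q$ for $s\ge1/2$. Put $\zeta=H(w)$. Then $\Delta\zeta=0$ a.e. outside the set $E=\{1/4<w<1\}\subset B_{3r}$, and
$$|\Delta\zeta|\le C\zeta(1-w)^{-2}(\varphi+|\nabla w|^2)\quad\text{in }E .$$
By \eqref{upper}, \eqref{index} and Lemma \ref{trunc},
$$C_g(K,B)\le C\int_E(1-w)^{q-2b}\big(\gamma^*(\varphi)+\gamma^*(|\nabla w|^2)\big)\,dx\le C\int_B\gamma^*(\varphi_0)\,dx .$$
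This proves \eqref{cmp2}.
\end{proof}

\section{The classical Wiener criterion and two examples}

\begin{proof}[Proof of Theorem \ref{classical}]
The first assertion follows from \eqref{chain}. Suppose that the series in \eqref{wiener} converges. By the outer regularity of capacity, there are smooth compact neighborhoods $K_k\subset B^{k-1}$ of $F_k$ for which the series still converges. Choose numbers $t_k\ge1$, with $t_k\to\infty$, such that
$$\sum_k(t_k+1)\,r_k^{2-N}\capa(K_k,B^{k-1})<\infty .$$
Let $2\delta_k=\dist(\partial K_k,F_k\cup\partial B^{k-1})$. The Keller--Osserman estimate for the cubic equation states that $\Delta w\ge\lambda w_+^3$ in $B_\delta(x)$ implies $w(x)\le C_2\lambda^{-1/2}\delta^{-1}$, with $C_2=C_2(N)$. Put
$$\lambda_k=(C_2/\delta_k)^2,\qquad g(t)=t_+^3+\sum_k\lambda_k(t-t_k)_+^3 .$$
The sum is locally finite. So $g$ is convex and satisfies \eqref{basic} and \eqref{KO}. Moreover $\gamma(t)\ge\lambda_k(t-t_k)_+^3$ for every $k$.

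Let $\varphi$ vanish outside the $\delta_k$-neighborhood of $F_k$, and let $u=u[\varphi,B^{k-1}]$. Applying the estimate to $u-t_k$, we find that $u\le t_k+1$ on $\partial K_k$. Since $u$ is subharmonic in $B^{k-1}\setminus K_k$, it follows that
$$C_g(F_k,B^{k-1})\le(t_k+1)\capa(K_k,B^{k-1}).$$
Thus $\CW_g(0,y)<\infty$, and Theorem \ref{main} applies.
\end{proof}

In both examples $\Omega$ is the unit ball with the origin and a sequence of disjoint closed balls removed. All boundary points other than $y=0$ satisfy \eqref{wiener}.

\begin{example}\label{ex1}
Let $N\ge3$ and $g(t)=e^t-1$. For all large $k$ remove $\bar B_{\delta_k}(x_k)$, where $|x_k|=r_k/2$ and $\delta_k^{N-2}=k^{-2}r_k^{N-2}$. The $(N-2)$-dimensional Hausdorff content of $F_k$ is at most $Ck^{-2}r_k^{N-2}$. So the condition of \cite{NV} fails at $0$.

Let $\varphi$ be uniformly distributed on $B_{\delta_k}(x_k)$, with mass $\kappa=c\,\delta_k^{N-2}\log(1/\delta_k)$. If $c$ is small,
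$$u[\varphi,B^{k-1}]\le\min\big(\log(1/\delta_k),\,C\kappa|x-x_k|^{2-N}\big).$$
The absorbed mass is then at most $C\delta_k^{-1}\kappa^{N/(N-2)}$, which is less than $\kappa/2$ for large $k$. Hence the $k$-th term of $\CW_g(0,0)$ is at least $c/k$, and a large solution exists.
\end{example}

\begin{example}\label{ex2}
Let $N=3$. We construct a convex $g$ and a domain for which $\bar u_0$ is large although \eqref{orlicz} fails at $0$. Put
$$g(t)=\sum_{j\ge0}\lambda_j(t-a_j)_+,\qquad a_0=0,\quad a_1=1,\quad a_{j+1}=e^{j^3}a_j\ \ (j\ge1),$$
where $\lambda_j=\delta_j^{-2}$ and $\delta_0=1$. The value $g(a_j)$ depends only on $\lambda_0,\dots,\lambda_{j-1}$. So we can choose, inductively, $s_j=4^{-k_j}$ with
$$s_j\le\delta_{j-1}/4,\qquad s_j^2g(a_j)\le1,$$
and then define $\delta_j=s_j/(j^2a_j)$. We have $g(t)\le2\lambda_jt$ on $[0,a_{j+1}]$. The interval $[2a_j,2a_{j+1}]$ contributes at most $Cj^3\delta_j\le Cjs_j$ to the integral in \eqref{KO}, so this condition holds. For $j\ge3$ remove $\bar B_{\delta_j}(x_j)$, where $|x_j|=s_j/2$.

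The function
$$w(x)=a_{j+1}\frac{\delta_j}{|x-x_j|}\exp\Big(2-\frac{2|x-x_j|}{\delta_j}\Big)$$
satisfies $\Delta w=4\lambda_jw\ge g(w)$ in $\Omega$. It is at least $a_j$ in the ball about $x_j$ of radius $j^3\delta_j/3=js_j/(3a_j)$. Let $u_n$ be the minimal large solution in $\Omega_n$ with $f=0$, extended by $+\infty$. Then $u_n\ge w$. The function $\min(u_n,a_j)+g(a_j)(4s_j^2-|x|^2)/6$ is nonnegative and superharmonic in $B_{2s_j}$. Comparing it with the capacitary potential of the above ball, we get $u_n\ge cj-1$ in $B_{s_j}$. Hence $\bar u_0$ blows up at $0$.

On the other hand, given $k$, let $i\ge3$ be the first index with $k_i\ge k$. Then $F_k\subset\bar B_{\delta_i}(x_i)\cup\bar B_{\delta_i}(0)$. The function equal to $\lambda_i$ on $B_{3\delta_i}(x_i)\cup B_{3\delta_i}(0)$, and to zero elsewhere, has Green potential at least $1$ on $F_k$. Since $g^*(\lambda_i)\le a_i\lambda_i$,
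$$\Capa_{g^*}(F_k,B^{k-1})\le Ca_i\delta_i=Cs_i/i^2 .$$
The series in \eqref{orlicz} is therefore dominated by $C\sum i^{-2}$.
\end{example}

\begin{thebibliography}{99}
\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, Berlin, 1996.
\bibitem{BP} P. Baras and M. Pierre, \emph{Singularit\'es \'eliminables pour des \'equations semi-lin\'eaires}, Ann. Inst. Fourier 34 (1984), 185--206.
\bibitem{BMP} H. Brezis, M. Marcus and A. C. Ponce, \emph{Nonlinear elliptic equations with measures revisited}, in Ann. of Math. Stud. 163, Princeton Univ. Press, 2007, 55--109.
\bibitem{DL} J.-S. Dhersin and J.-F. Le Gall, \emph{Wiener's test for super-Brownian motion and the Brownian snake}, Probab. Theory Related Fields 108 (1997), 103--129.
\bibitem{Ke} J. B. Keller, \emph{On solutions of $\Delta u=f(u)$}, Comm. Pure Appl. Math. 10 (1957), 503--510.
\bibitem{Ku} S. E. Kuznetsov, \emph{Removable singularities for $Lu=\Psi(u)$ and Orlicz capacities}, J. Funct. Anal. 170 (2000), 428--449.
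\bibitem{La} D. A. Labutin, \emph{Wiener regularity for large solutions of nonlinear equations}, Ark. Mat. 41 (2003), 307--339.
\bibitem{Ma} M. Marcus, \emph{Remarks on nonlinear equations with measures}, arXiv:1102.5692.
\bibitem{MV} M. Marcus and L. V\'eron, \emph{Maximal solutions of semilinear elliptic equations with locally integrable forcing term}, Israel J. Math. 152 (2006), 333--348; arXiv:0805.2529.
\bibitem{MV2} M. Marcus and L. V\'eron, \emph{Maximal solutions for $-\Delta u+u^q=0$ in open or finely open sets}, J. Math. Pures Appl. 91 (2009), 256--295; arXiv:0810.1667.
\bibitem{NV} Q.-H. Nguyen and L. V\'eron, \emph{Wiener criteria for existence of large solutions of quasilinear elliptic equations with absorption}, Potential Anal. 42 (2015), 681--697; arXiv:1308.2956.
\bibitem{Os} R. Osserman, \emph{On the inequality $\Delta u\ge f(u)$}, Pacific J. Math. 7 (1957), 1641--1647.
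\bibitem{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa (4) 3 (1976), 697--718.
\bibitem{Ve} L. V\'eron, \emph{On the equation $-\Delta u+e^u-1=0$ with measures as boundary data}, arXiv:1103.3023.
\end{thebibliography}
\end{document}
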